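# D'Ambra's compactness theorem for smooth Lorentz metrics

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

D'Ambra [D] proved in 1988 that a closed, simply connected, **real-analytic** Lorentz manifold has compact isometry group. Whether this holds for smooth metrics has remained open in every dimension at least 4; the question is stated in [F2] and [MP]. The best previous results are these.

- For analytic metrics, Zeghib [Z2] allowed further fundamental groups, and Melnick–Pecastaing [MP] treated the conformal group.
- For smooth metrics, dimension 3 is settled [Z1, F2].
- In higher dimensions, smooth results need extra hypotheses, such as a somewhere timelike Killing field [PZ] or a subgroup of exponential growth [F3].

We remove analyticity in all dimensions.

**Theorem A.** *Let $(M,g)$ be a closed connected $C^\infty$ Lorentz manifold with noncompact isometry group. Then a subgroup of index at most 2 in $\pi_1(M)$ has a homomorphism to $\widetilde{\mathrm{PSL}}_2(\mathbb R)$ with infinite image. In particular, the isometry group is compact whenever $\pi_1(M)$ is finite or has Kazhdan's property (T).*

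We start from a theorem of Zeghib [Z1, Theorem 1.2]. Every divergent sequence of isometries has a subsequence $(f_k)$ for which
$$\{\lim w_k : w_k\in TM,\ Df_k(w_k)\text{ bounded}\}$$
is the tangent bundle of a Lipschitz foliation by totally geodesic null hypersurfaces. Call these *limit foliations*. Zeghib left open whether two of them can differ and yet coincide somewhere.

**Theorem B.** *Every limit foliation is $C^\infty$. Two limit foliations are equal or everywhere transverse.*

In the smooth category, local Killing fields exist a priori only on an open set. We study its boundary by the method Frances [F1] used to prove maximality of Cartan geometries. Structure on an open subgeometry extends to its accessible Cauchy boundary. The deck group must still act freely and properly there, and this rules out the boundary. We apply this in Propositions 5 and 10. Proposition 8 is a measure-theoretic counterpart on a boundary leaf.

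We also use these classical facts.

- **Lie.** A transitive finite-dimensional Lie algebra of vector fields on an interval is locally $\mathbb R$, $\mathfrak{aff}(\mathbb R)$ or $\mathfrak{sl}_2$, acting projectively. It determines a projective structure.
- **Kostant–Rosenlicht.** Orbits of unipotent linear groups are closed.
- **Łojasiewicz.** On a compact set, a power of the distance to a real algebraic set is bounded by a constant times the size of its defining polynomials.
- **[DO], [ADZ, Lemma 2.1].** A Lorentz subalgebra that contains a null rotation and preserves no null line is $\mathfrak{so}(\Sigma)\oplus\mathfrak c$. Here $\Sigma$ is a Lorentz subspace of dimension at least 3 and $\mathfrak c\subset\mathfrak{so}(\Sigma^\perp)$.
- **[PR].** If $\Sigma^\perp$ is totally geodesic and $\Sigma$ is umbilic with parallel mean curvature, the metric is locally a warped product with fibres tangent to $\Sigma$.

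## 2. Preliminaries

Surfaces are trivial, so assume $\dim M\ge3$. After passing to a cover of degree at most 2, fix a unit timelike field $T$ and the Riemannian metric $g+2T^\flat\otimes T^\flat$. Let $G$ be the group of isometries preserving time orientation. It is noncompact, acts properly on frames, and preserves the finite volume. For Theorem A we must prove:

> $(*)$ $\pi_1(M)$ has a homomorphism to $\widetilde{\mathrm{PSL}}_2(\mathbb R)$ with infinite image.

This holds if $M$ has a co-oriented transversally projective foliation of codimension one. Indeed, if its holonomy were finite, a finite cover of $M$ would submerse to $\widetilde{\mathbb{RP}^1}\cong\mathbb R$.

### Killing transport

Write $(a\wedge b)w=g(a,w)b-g(b,w)a$ and $\tau_j=\nabla^jR$. On $TM\oplus\mathfrak{so}(TM)$ put
$$D_W(Y,A)=(\nabla_WY-AW,\ \nabla_WA-R(W,Y)),\qquad \Lambda_j(Y,A)=\nabla_Y\tau_j-A\cdot\tau_j .$$
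Parallel sections are the 1-jets of Killing fields, and the curvature of $D$ is given by $\Lambda_0$. We have the standard identity (Kostant, Nomizu)
$$\nabla_W(\Lambda_j s)=(\Lambda_{j+1}s)(W,\dots)+\Lambda_j(D_Ws).\tag{1}$$

A *slab* is the union of an open interval of plaques in a small foliation box. Since $D$ is linear, a Killing field on a slab has bounded 1-jet, which extends continuously to the boundary plaques. This is the form of the extension principle of [F1] that we need.

### Limit foliations

Let $F$ be the limit foliation of $(f_k)$. Put $N=TF^\perp$ and $S=TF/N$, with its Euclidean metric $\langle\,,\rangle$. In any null line, $n_T$ denotes the vector with $g(n_T,T)=-1$. Call $\sigma_T=T^\perp\cap TF$ *horizontal*. For $f\in G$ define
$$v_f=\sigma_{f^*T}-\sigma_T\in \mathrm{Hom}(S,N),\qquad Df(n_T)=\chi_f\,n_T .$$
Using $n_T$, we regard $v_f$ as a vector of $S$. Then
$$\text{if }v_{f_k}(x_k)\text{ is bounded, then }\chi_{f_k}(x_k)\to0.\tag{2}$$
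Otherwise $\chi_{f_k}(x_k)\to\infty$ along a subsequence, by properness, and bounded vectors uniformly transverse to $F$ are contracted.

Use adapted frames $(n,e_i,n')$, with $n\in N$, $e_i\in TF$ orthonormal, and $n'$ null, orthogonal to the $e_i$, with $g(n,n')=1$. In suitable bounded frames, $Df_k(x)=\mathrm{diag}(\lambda_k^{-1},1,\dots,1,\lambda_k)$ with $\lambda_k\to\infty$. The $\tau_j$ are invariant and bounded, so
$$\text{a component of }\tau_j\text{ with more arguments }n\text{ than }n'\text{ vanishes.}\tag{3}$$
For $P,Q\in TF$ it follows that
$$R(P,n)n=0,\qquad R(P,n)Q=B(P,Q)\,n,$$
where $B$ is a bilinear form on $S$. On a leaf $L$, the metric of $S$, the connections on $S$ and $N$, and $B$ are all *basic*: they descend to the local quotients $L/N$.

Since $\nabla T$ is bounded and $f$ is an isometry, there is $C$ independent of $f$ such that
$$\nabla_n\sigma_{f^*T}=\beta\otimes n\quad\text{with }|\beta|\le C.\tag{4}$$

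**Lemma 1.** *Geodesics tangent to $N$ are complete.*

*Proof.* Suppose $\gamma$ is maximal on $[0,\ell)$ with $\ell<\infty$ and $\dot\gamma(0)=\pm n_T$. Then $\|\dot\gamma\|\to\infty$. Write $v_f=v_0\otimes\dot\gamma$ along $\gamma$. As $v_f$ is bounded on $M$, we have $v_0\to0$, so $|v_f(\gamma(0))|\le 2C\ell$ by (4). By (2), $\chi_{f_k}(\gamma(0))\to0$. Then $f_k\gamma$ lives longer than $\ell$ for large $k$, which is absurd. ∎

An *element* at $p\in L$ is a complement $\sigma$ of $N_p$ in $T_pL$. Put
$$\mathcal T=N\oplus\mathrm{Hom}(S,N)=\{(Y,e\wedge n):Y\in N,\ e\in S\}.$$
This subbundle is $D$-invariant along leaves. Define $\sigma+(Y,\eta)$ by parallel transporting the graph of $\eta$ over $\sigma$ to $\exp Y$. The elements along an $N$-geodesic thus form an affine space over $\mathcal T_p$.

The *defect* of a path of elements is the pair consisting of the $N$-component of its velocity relative to $\sigma$, and $\nabla\sigma$. Variations through $N$-geodesics in $L$ have affine Jacobi fields, because $R(P,n)n=0$. Commuting the two derivatives of such a variation gives, over a path $c$,
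$$\mathrm{def}(\sigma+(Y,\eta))=\mathrm{def}(\sigma)+\big(\nabla Y-\eta(\dot c),\ \nabla\eta-B(\dot c,\cdot)Y\big)=\mathrm{def}(\sigma)+D(Y,\eta).\tag{5}$$
So any element can be *transported* with zero defect over any path, sliding along $N$ as needed. This transport is affine, with linear part the $D$-transport. The elements $\sigma_T$ have bounded defect, and horizontal lifts of geodesics of $L/N$ exist for all time. Hence **the leaves are geodesically complete**. In particular, Killing fields tangent to a leaf are complete on its universal cover.

A *solution* on $L$ is a $D$-parallel section of $\mathcal T$ over $\tilde L$. Equivalently, it is a basic section $Y$ of $N$ with $\nabla^2Y=B\otimes Y$. It is *positive* if it is everywhere future directed and nonzero. A nonzero solution of constant weak sign has no zeros. Put
$$H_p=\{e\in S_p:(0,e\wedge n)\text{ is the value of a solution}\},\qquad d(p)=\dim H_p .$$
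Paths lift to nearby leaves, so limits of solutions are solutions and $d$ is upper semicontinuous.

Along almost every leaf, $N$ is transversally differentiable. There we define $\xi\in S$ by the first formula below; the second is the Jacobi equation:
$$\nabla_Wn\equiv-g(n,W)\,\xi \pmod N,\qquad \nabla\xi+\xi\otimes\xi=B^{\mathsf T}.\tag{6}$$
The basic field $\xi$ is the logarithmic derivative of the infinitesimal separation of leaves, which is a section of $TM/TF=N^*$.

**Lemma 2.** *Let $h_k\in G$ and $p_k\to p$, and let $p_k'$ lie on the $N$-geodesic of $p_k$. Put $a_k=\sigma_{h_k^*T}(p_k')-\sigma_T(p_k)$. Suppose that $|a_k|\to\infty$ and that $n_{h_k^*T}(p'_k)$, parallel transported to $p_k$, is $o(|a_k|)$. Then every limit of $a_k/|a_k|$ is a solution. It is also the limit of the normalized differences when both ends move over a fixed path, horizontally for $T$ and $h_k^*T$ respectively.*

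*Proof.* Both defects are $o(|a_k|)$, so (5) gives the last assertion. Over a small loop, each horizontal lift returns within bounded distance of its start, in its own Riemannian metric. By (4), the difference changes by $o(|a_k|)$. So the transport of the limit depends only on the homotopy class of the path. ∎

Take $h_k=\mathrm{id}$ and $N$-segments whose lengths tend to infinity. Lemma 1 and compactness give the hypotheses. Thus *every leaf has a positive solution, and the affine length of a long $N$-segment moved horizontally varies approximately like a positive solution.*

**Lemma 3.** *If a null rotation $e\wedge n\neq0$ annihilates $R$ and $\nabla R$ at $p$, then $B_p$ is symmetric and $(\nabla_eB)(e,e)=0$.*

*Proof.* By (3), the parts of $R$ and $\nabla R$ of boost weight zero are annihilated by $e\wedge n$. They are therefore invariant under $\mathfrak{so}(\Sigma)\cong\mathfrak{sl}_2$, where $\Sigma=\mathrm{span}(n,e,n')$. The space $\Sigma$ has no invariant 2-form, and the Bianchi identity excludes its invariant 3-form. Hence $R(P,Q)n=0$ on $TF$, which by Bianchi is the symmetry of $B$. Finally, $\Sigma\otimes\mathrm{Sym}^2\Sigma$ has no invariants, which gives the second assertion. ∎

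When $B$ is symmetric, $N$ is flat along leaves. We then fix a future parallel section $n_0$ over $\tilde L$ and regard solutions as basic functions with $\mathrm{Hess}\,y=yB$. The next lemma is a foliated version of computations in [HPW].

**Lemma 4.** *Suppose that at each point of $L$ some $e\in H$ satisfies the hypothesis of Lemma 3. Let $y$ be a positive solution and split $\nabla\log y=\xi_H+\xi^\perp$ along $H\oplus H^\perp$.*

1. *$H$ is integrable and is parallel along $H^\perp$. The operator $B$ acts on it by a scalar $\kappa$.*
2. *$K=\kappa-|\xi^\perp|^2$ is independent of $y$ and constant along $H$. On the leaves of $H$, every solution $y_1$ has intrinsic Hessian $Ky_1\langle\,,\rangle$.*
3. *$|\xi_H|^2\le K$ and $\mathrm{div}_S\,\xi_H=dK-|\xi_H|^2$. If $K$ vanishes at a point, the positive solution is unique up to scale.*

*Proof.* Here write $\xi=\nabla\log y$. A function $y_1=y\psi$ is a solution exactly when
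$$\nabla_P\nabla\psi=-\langle\xi,P\rangle\nabla\psi-d\psi(P)\,\xi .\tag{7}$$
These gradients $\nabla\psi$ span $H$. So $H$ is parallel along $H^\perp$ and has second fundamental form $-\langle\,,\rangle\xi^\perp$.

At a zero of $y_1$ with gradient $e$, the Ricci identity reads $R^S(P,Q)e=\langle e,P\rangle BQ-\langle e,Q\rangle BP$. Pairing with $e$ shows that $Be\in\mathbb Re$. This proves (1), and the Hessian formula follows.

If $d\ge2$, the Ricci identity on a leaf of $H$ shows that $K$ is constant on it. If $d=1$, then $\kappa$ is constant along $H$ by Lemma 3. Also $\nabla_e\xi^\perp\in H$ by (7) and the Riccati equation, so $|\xi^\perp|$ is constant too.

Geodesics of the leaves of $H$ are complete, and along them $\ddot y=Ky$ with $y>0$. This forces $|\xi_H|^2\le K$. The divergence formula follows by taking the trace. Finally, two logarithmic gradients differ by a vector of $H$, which gives uniqueness. ∎

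## 3. Two limit foliations

**Proposition 5.** *If $F_1\ne F_2$ are limit foliations, they are smooth and everywhere transverse, and $(*)$ holds.*

*Proof.* Let $O$ be a component of $\{N_1\neq N_2\}$. Totally geodesic leaves that are tangent somewhere coincide, so $O$ is saturated for both foliations. On $O$ we have $TM=N_1\oplus S\oplus N_2$. Let $\nabla'$ be the projection of $\nabla$ to this splitting, and let $E_p$ generate the boosts of $N_1\oplus N_2$ at $p$. By (3), the $\tau_j$ are boost invariant and $\nabla'$-parallel along $N_1$ and $N_2$.

The distribution $S$ is totally geodesic. By (5), the universal cover of a leaf of $F_i$ is $Q\times\mathbb R$, where $Q$ is the complete universal cover of a leaf of $S$. Sliding along $N_1$ and $N_2$ identifies all these $Q$ isometrically and respects the $\tau_j$.

**Step 1: the fields $\xi_1,\xi_2$ of (6) are invariant under sliding, almost everywhere.** Suppose two leaves of $F_1$, say, give different fields $\xi_1,\xi_1'$ on $Q$. They solve the same Riccati equation, so they differ at every point. Since $\nabla_{n_2}\tau_j=(\xi_1\wedge n_2)\cdot\tau_j$, the rotation $(\xi_1-\xi_1')\wedge n_2$ annihilates every $\tau_j$. By boost invariance, so does $(\xi_1-\xi_1')\wedge n_1$. Lemmas 3 and 4 now apply throughout $O$, with $K>0$. Both $\xi_1$ and $\xi_2$ are logarithmic gradients of positive solutions on $Q$.

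Along $S$, the density of the volume has logarithmic gradient $\xi_1+\xi_2$. So $P=(\xi_1+\xi_2)_H$ has divergence
$$(dK-|\xi_{1,H}|^2)+(dK-|\xi_{2,H}|^2)+|P|^2\ge0 .$$
Its flow is complete on almost every leaf of $S$, and the volume is finite. Hence the divergence vanishes almost everywhere. Thus $d=1$ and $\xi_{1,H}=-\xi_{2,H}=\pm\sqrt K\,e$, with $e$ a local unit section of $H$. The sign is constant on almost every plaque of both foliations, so it is locally constant. This proves the claim.

The fields $N_i,\xi_i$ are now locally Lipschitz. By (6), their first derivatives are smooth functions of themselves. So they are smooth on $O$.

**Step 2: Killing fields.** Let $\mathcal Q\to\tilde O$ be the bundle of frames adapted to the splitting. The connection $\nabla'$ gives it a parallelism of complete vector fields:

- horizontal fields $\mathcal N_1,\mathcal N_2$ in the null directions;
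- horizontal fields $\mathcal S_i$ along $S$;
- the vertical boost field $\mathcal B$, and vertical rotations.

The torsion and curvature of $\nabla'$ are boost invariant and parallel along $N_1,N_2$. Hence the structure functions of the parallelism lie in the algebra $\mathcal I$ of smooth functions killed by $\mathcal N_1,\mathcal N_2,\mathcal B$. Boost invariance also makes $[\mathcal S_i,\mathcal N_j]$ a multiple of $\mathcal N_j$. So all flows of the parallelism preserve $\mathcal I$, and they preserve $\mathcal D=\bigcap_{\phi\in\mathcal I}\ker d\phi$. In particular $\mathcal D$ is a smooth subbundle.

Consider the connection on $T\mathcal Q$ given by $Y\mapsto[X,Y]$ for $X$ in the parallelism. It preserves $\mathcal D$. It is flat on $\mathcal D$, because $\mathcal D$ kills the structure functions. So each vector of $\mathcal D$ extends to a field commuting with the parallelism. Such a field is complete, since it commutes with a transitive family of complete flows.

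Let $\mathcal G$ be the Lie group of isometries of $\tilde O$ preserving $N_1$, $N_2$ and time orientation. Its orbits in $\mathcal Q$ are therefore tangent to $\mathcal N_1,\mathcal N_2,\mathcal B$. In particular, each $E_p$ is the linear part of an element of $\mathrm{Lie}\,\mathcal G$ vanishing at $p$, which we also call $E_p$.

**Step 3: $O=M$.** The group $\mathcal G$ contains $\Gamma=\pi_1(O)$ and acts freely and properly on $\mathcal Q$. On the orbit of a frame at $q$, the flow of $\mathcal B$ is right multiplication by $\mathbf A=\exp(\mathbb RE_q)$. It preserves volume, so the modular function of $\mathcal G$ is trivial on $\mathbf A$. Since $O$ has finite volume, Fubini's theorem provides $q$ for which $\Gamma\backslash\mathcal G/\mathbf A$ has finite invariant measure $m_0$.

Let $\mathcal R$ be the normal subgroup generated by $\mathbf A$. The Killing field $E_p$ does not change when $p$ moves along $S$. If $E_p\in\mathrm{Lie}\,\mathcal R$, then the $\mathcal R$-orbits over $p$ are tangent to $\mathcal N_j$, because $[\mathcal B,\mathcal N_j]=\pm\mathcal N_j$. So every $E_p$ equals $\mathrm{Ad}(h)E_q$ for some $h\in\mathcal R$, and the modular function is $1$ at $h$.

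Suppose $O\neq M$. Take a slab $U\subset O$ with a boundary plaque in $\partial O$, lift it to $\tilde O$, and let $p\in U$ tend to a point of that plaque. The fields of $\mathrm{Lie}\,\mathcal G$ have bounded 1-jets on $U$, and their flows stay in $\tilde O$. So there is a fixed identity neighbourhood $\mathcal U\subset\mathcal G$ such that elements of $\mathcal U^{-1}\mathcal U$ keep $p$ in $U$ and have uniformly bounded derivative at $p$. Consequently
$$\big|\{t:\exp(tE_p)\in\mathcal U^{-1}\mathcal U\}\big|\le C/\|E_p\|,$$
where $\|E_p\|$ is the Riemannian norm of the endomorphism.

No two points of $U$ are $\Gamma$-equivalent, so $\mathcal Uh\mathbf A/\mathbf A$ injects into $\Gamma\backslash\mathcal G/\mathbf A$. Hence
$$\mathrm{Haar}(\mathcal U)=\mathrm{Haar}(\mathcal Uh)\le Cm_0/\|E_p\| .$$
But $N_1$ and $N_2$ merge at $\partial O$, so $\|E_p\|\to\infty$. This is a contradiction.

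Thus $O=M$. The algebra $\mathrm{Lie}\,\mathcal G$ is transitive on the local leaf spaces of $F_1$, so $F_1$ is transversally projective by Lie's theorem. ∎

## 4. A single limit foliation

From now on $F$ is the only limit foliation, so $G$ preserves it. We have $|v_{f^{-1}}(fx)|=\chi_f(x)|v_f(x)|$. Applying (2) to a sequence and to its inverses gives
$$|v_f|\to\infty\quad\text{and}\quad\chi_f|v_f|\to\infty\qquad\text{uniformly on }M\text{ as }f\to\infty .\tag{8}$$

Let $\mathfrak g_p$ be the space of $(Y,A)$ at $p$ whose $D$-transport along every path in the leaf is killed by all $\Lambda_j$. Put
$$\mathfrak a_p=\mathfrak g_p\cap\mathcal T_p,\qquad V_p=\{e\in S_p:(0,e\wedge n)\in\mathfrak a_p\}.$$
Since $\Lambda_0$ is the curvature of $D$, members of $\mathfrak a_p$ are solutions, and $V\subset H$. The families $\mathfrak g,\mathfrak a,V$ have closed graphs. Let $\Omega$ be the dense open saturated set where $\dim\mathfrak g$ and $\dim\mathfrak a$ are locally constant. The next lemma is a leafwise form of Gromov's integrability theorem.

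**Lemma 6.** *Let $p_t$ be the $T$-orbit of $p$. A unit vector of $\mathfrak g_{p_t}$, transported back to $p$, lies within $O(t^\infty)$ of $\mathfrak g_p$. On $\Omega$, $\mathfrak g$ is a flat bundle of Lie algebras of Killing fields.*

*Proof.* Finitely many paths $c$ and indices $j$ suffice to define $\mathfrak g_p$. Lift each $c$ along $T$ to the leaf of $p_t$. Transport the vector along the lift, and then down the $T$-segments, which have length $O(t)$. By (1) and Taylor's formula, every $\Lambda_j$ is $O(t^\infty)$ on the resulting rectangle. This includes the curvature $\Lambda_0$, so the two routes around the rectangle agree up to $O(t^\infty)$. The first assertion follows.

On $\Omega$, it shows that $\mathfrak g$ is parallel along $T$ as well as along the leaves. It is flat because $\Lambda_0$ vanishes on it. ∎

**Lemma 7.** *For $p\in L$ and $c_0>0$ there is $C(p)<\infty$ such that $\mathrm{dist}(v_f(p),V_p)\le C(p)$ whenever $\chi_f(p)\ge c_0$. Here $f$ may be any local isometry defined along $\tilde L$ that maps it onto a leaf.*

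*Proof.* Fix a path in $L$ from $p$ and a component of some $\tau_j$. For $a\in\mathcal T_p$, transport the element $\sigma_T(p)+a$ over the path, together with $n_T(p)$ and a basis of $S_p$. Let $\phi(a)$ be the chosen component in the resulting frame. By (3) and (5), $\phi$ is a polynomial.

Its derivative in the direction $b$ is the corresponding component of $\Lambda_j$ applied to the transport of $b$. So the span of all these polynomials is stable under differentiation, and $\mathfrak a_p$ is the space of translations preserving them all. Choose a finite-dimensional subspace with the same two properties. The group $\mathcal T_p$ acts unipotently on its dual, so the orbit of the evaluation at $0$ is closed. Hence evaluation is a proper map on $\mathcal T_p/\mathfrak a_p$.

For $a=(0,v_f(p))$, the map $f$ carries the construction to the transport of $\sigma_T(fp)$ over a horizontal path of fixed length. The resulting frame is bounded, up to the boost $\chi_f(p)$. By (3), this boost multiplies nonzero components by nonpositive powers of $\chi_f(p)$. So each $\phi(a)$ is bounded independently of $f$. ∎

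The best constant $C(p)$ for $f\in G$ is measurable. Apply the lemma to $f$ at $p$ when $\chi_f(p)\ge1$, and to $f^{-1}$ at $fp$ otherwise. Invariance of volume and (8) give
$$\mathrm{dist}(v_f,V)/|v_f|\to0\quad\text{in measure as }f\to\infty.\tag{9}$$
So $V\neq0$ almost everywhere, and hence everywhere. Lemma 4 now applies to every leaf, and $V=H$ wherever $d=1$.

**Proposition 8.** *If $K(x)>0$, then $d(x)=1$.*

*Proof.* Suppose the maximum $d_0$ of $d$ on $\{K>0\}$ is at least $2$. The function $\kappa$ is continuous and $H$ has closed graph, so $K$ is upper semicontinuous. For $K_0>0$, the set $\mathcal L=\{d=d_0,\ K\ge K_0\}$ is therefore compact, and $H$ and $K$ are continuous on it.

On a leaf write $n_T=\nu n_0$. If $ds$ is arclength along $N$, then $\nu\,ds$ is affine length. Let $|v_f|_0=\nu|v_f|$ be the norm of $v_f$ in units of $n_0$.

**A finite measure.** For small $K_0$ we define a nonzero finite measure $m$ on $\mathcal L$. Let $w$ denote its density along leaves, relative to the Riemannian leaf volume.

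(i) If $\{d=d_0,K>0\}$ has positive volume, let $m$ be the volume on $\mathcal L$. By (6), $w/\nu$ is a positive solution on almost every leaf.

(ii) Otherwise, note that this set is relatively open in the closed saturated set $\{d\ge d_0\}$. So it meets a leaf $L$ that is isolated from $\{d\ge d_0\}$ on its future side. For $x\in L$, let $\delta(x)$ be the first positive time at which the $T$-orbit of $x$ meets $\{d\ge d_0\}$, truncated at $1$. These orbit segments are disjoint, so $\delta$ is integrable on $L$. Let $m$ be the measure on $L\cap\mathcal L$ with density
$$w=\min(\delta,\ 1/|v_f|),$$
where $f\in G$ will be chosen large. Where $\delta$ is small, $\delta/\nu$ is the separation of two nearby leaves. After normalization it is then close to a positive solution on bounded sets.

**Two estimates.** For $x\in\mathcal L$ and a unit vector $e\in H_x$, let $\gamma_e$ be the geodesic of the leaf of $H$. Give the unit sphere its probability measure. By Lemma 4, every solution satisfies
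$$y(\gamma_e(r))=y(x)\cosh(\sqrt Kr)+K^{-1/2}\langle\nabla y(x),e\rangle\sinh(\sqrt Kr).\tag{10}$$

(α) *For each $\epsilon>0$ there is $c>0$ such that every positive solution satisfies $y(\gamma_e(r))\ge c\cosh(\sqrt{K_0}\,r)\,y(x)$, outside a set of $e$ of measure $\epsilon$.*

This follows from (10), Lemma 4(3) and $d_0\ge2$.

(β) *There is $\epsilon_0>0$ such that, for each $r$, all large $f$ and all $x\in\mathcal L$, we have $|v_f|_0(\gamma_e(r))\le3|v_f|_0(x)$ on a set of $e$ of measure at least $\epsilon_0$.*

To prove this, take $x_k\to x$ and $h_k\to\infty$ in $G$. By (8), Lemma 2 applies with $p_k'=p_k$. Together with (4), it shows that a subsequence of $v_{h_k}/|v_{h_k}|_0(x_k)$ converges locally uniformly to a basic field $v$ along the leaf of $x$. Moreover, for each $p$ there is a solution $y_p$ with $y_p(p)=0$ and
$$|v(q)-\nabla y_p(q)|\le C|y_p(q)|\quad\text{for all }q.\tag{11}$$
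In particular, $v$ and $p\mapsto y_p$ are locally Lipschitz, with uniform constants.

Let $p_\pm$ be at a small fixed distance $\rho$ from $x$, on the geodesic of $H$ in the direction $\pm v(x)$. Then $y_{p_\pm}(x)=\mp\rho+O(\rho^2)$. By (10), each of $y_{p_+}$ and $y_{p_-}$ keeps its sign along $\gamma_e$ for a set of $e$ of measure at least $\frac12+\epsilon_0$, with $\epsilon_0>0$ uniform.

For $e$ in both sets, the intermediate value theorem gives $p$ between $p_-$ and $p_+$ with $y_p(\gamma_e(r))=0$. The quantity $|\nabla_Hy_p|^2-Ky_p^2$ is constant along $H$. So (11) gives $|v(\gamma_e(r))|=|v(p)|\le2$. This proves (β).

**The contradiction.** Let $\Phi_r$ be the horizontal lift of the geodesic flow of $H$ to the unit sphere bundle of $H$ over $\mathcal L$. It permutes the $N$-lines. It preserves the Liouville measure transverse to $N$ within the leaves, because $H$ is parallel along $H^\perp$.

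Let $I$ be the $N$-segment of length $\ell$ from $x$, and let $I_e$ be its image under $\Phi_r$ in the direction $e$. If $\bar J$ is the spherical average of the Jacobian of $\Phi_r$ for $m\times de$, then
$$\int_I\bar J\,w\,ds=\int\Big(\int_{I_e}w\,ds\Big)de .$$

Choose first $r$, then $\ell$, then $f$ large. By Lemma 2, the ratio of the affine lengths of $I_e$ and $I$ is close to $y(\gamma_e(r))/y(x)$, for a positive solution $y$ independent of $e$. Also, $w/\nu$ is nearly constant on $I$ and on $I_e$. These approximations are uniform because $\mathcal L$ is compact.

By (α) and (β), there are $c'>0$ independent of $r$ and a set of $e$ of measure $\epsilon_0/2$ on which

- the ratio of affine lengths is at least $c'\cosh(\sqrt{K_0}\,r)$;
- the ratio of the values of $w/\nu$ is at least $c'$.

So for $r$ large, $\int_I\bar Jw\,ds\ge2\int_Iw\,ds$ for almost every $I$. The flow of $n_T$ preserves leaf volume, so averaging along it gives $\int\bar J\,dm\ge2m(\mathcal L)$. But $\Phi_r$ is a bijection, so $\int\bar J\,dm=m(\mathcal L)$. ∎

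It follows that $\{K>0\}$ is open, since $\{d=1\}$ is open and $K$ is continuous on it.

Call a foliation box in $\Omega$ *good* if $F$ is smooth on it and is preserved by $\mathfrak a_p$ for all its points $p$. In a good box, $\mathfrak a_p$ is spanned by fields vanishing somewhere on the plaque of $p$, because $V\ne0$. Suppose $Y$ has 1-jet $(0,e\wedge n)$ at $p$, and let $u$ be a local first integral. Differentiating $Yu=\bar Y(u)$ twice and using (6) gives
$$\bar Y=\bar Y'=0,\qquad \bar Y''=\lambda\langle\xi,e\rangle\quad\text{at }u(p),\text{ with }\lambda\neq0.\tag{12}$$

**Lemma 9.** *If $K\equiv0$, good boxes cover a dense set. Otherwise $\{K>0\}$ contains a good box.*

*Proof.* Work on the dense open subset of $\Omega$ where the isotropy algebras $\mathfrak i_p\subset\mathfrak g_p$ have locally constant dimension. Each contains a null rotation fixing $N_p$. Objects defined semialgebraically from $\mathfrak i_p$ are smooth on a dense open set and are $\mathfrak g$-invariant. So on any open set where $\mathfrak i_p$ preserves $N_p$, which is then its only invariant null line, good boxes cover a dense set.

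Where $\mathfrak i_p$ does not preserve $N_p$, we have $\mathfrak i_p=\mathfrak{so}(\Sigma_p)\oplus\mathfrak c$, with $N\subset\Sigma$ and $(\Sigma\cap TF)/N=V$. Invariance under $\mathfrak{so}(\Sigma)$ makes $\Sigma^\perp$ totally geodesic and $\Sigma$ umbilic with parallel mean curvature. So the metric is locally a warped product with fibres of constant curvature. The algebra $\mathfrak g$ contains the Killing algebra of the fibre, and $F$ comes from a foliation of the fibre by null hyperplanes.

If $K\equiv0$, then $\xi\perp V$, so $N$ is parallel in the fibre by (6). The fibre is then flat, the hyperplanes are parallel, and small boxes are good.

Now consider the $G$-invariant open set with this warped structure and $K>0$. By Proposition 8, its fibres are three-dimensional, of curvature $-K$. Up to scale they are modelled on $\mathrm{PSL}_2(\mathbb R)$, whose null planes are $\{h:h(-b)=a\}$ with $a,b\in\mathbb{RP}^1$.

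Develop the universal cover of a fibre. Killing fields tangent to leaves are complete, so each leaf maps bijectively onto a null plane. The leaf space is then Hausdorff. Indeed, two limits of one sequence of leaves develop onto the same plane, and injectivity on the approximating leaves forces them to coincide. So the leaf space is an interval, on which we get a Lipschitz curve $(a,b)$. The separation of leaves is $\dot a\,e^{r}+\dot b\,e^{-r}$, up to positive factors, where $r$ is normalized arclength along $H$. It is positive, so $a$ and $b$ are nondecreasing.

Normalize the development at each point $p$ using $N$ and the projection of $T$, so that $(a,b)=(0,0)$ at $p$. Up to exchanging $a$ and $b$, an element $f\in G$ carries the curve of $p$ to the curve of $fp$ by
$$1/a\mapsto\chi_f\,(1/a+\rho),\qquad 1/b\mapsto\chi_f\,(1/b-\rho),$$
where $\rho\geq0$ is proportional to the size of the $V$-component of $v_f(p)$. By (8) and (9), $\rho\to\infty$ and $\chi_f\rho\to\infty$ in measure.

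Let $\epsilon(p)$ be the value of $\min(a,b)$ when the forward curve first reaches $\max(a,b)=1$, and put $\epsilon(p)=1$ if it never does. Suppose neither coordinate is ever constant on an interval. Then $\epsilon>0$ everywhere. Following the curve of $p$ until $b=1/\rho$ shows that $\epsilon(fp)\le1/(\chi_f\rho)$ once $\rho$ and $\chi_f\rho$ are large. So $\epsilon\circ f\to0$ in measure, contradicting invariance of volume.

Hence one coordinate is constant on some interval. There $F$ is smooth and is preserved by the null rotations fixing $N$. This gives a good box. ∎

**Proposition 10.** *If $K\not\equiv0$, then $F$ is smooth and transversally projective.*

*Proof.* Take a good box in $\{K>0\}$. By Lemma 4(3), $\xi_H\ne0$ on an open part of it. By (12) and Lie's theorem, the fields of $\mathfrak g$ preserving $F$ induce a transitive $\mathfrak{sl}_2$ on some interval of leaves. Let $O$ be the corresponding component of the set of points of $\Omega\cap\{d=1\}$ near which this happens. It is open and saturated, and $F$ is smooth on it. These fields form a Lie algebra $\mathfrak h$ on $\tilde O$.

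A field $W\in\mathfrak h$ with elliptic image in $\mathfrak{sl}_2$ is everywhere transverse to $F$. Its flow commutes with the exponential maps of the complete leaves, so its existence time is constant along each leaf. Hence one flow line meets every leaf of $\tilde O$. The developing map therefore identifies the leaf space with an interval $J\subset\widetilde{\mathbb{RP}^1}$.

Suppose $J$ has an endpoint. A finite-index subgroup of $G$ preserves $O$, by finiteness of volume, and its lifts fix that endpoint. Let $u$ be an affine coordinate with a pole there. Off countably many leaves, the equation
$$\nabla^2u=-(du\otimes\zeta^\flat+\zeta^\flat\otimes du)$$
defines an invariant lift $\zeta\in TF$ of $\xi$ on $O$. If $\beta n_T$ is its $N$-component, invariance gives
$$\langle v_f,\xi\rangle=\beta-(\beta\circ f)/\chi_f .$$
By (8), this is $o(|v_f|)$ in measure. By (9), $\xi_H=0$ almost everywhere on $O$, which is false.

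So $J=\widetilde{\mathbb{RP}^1}$ and all these fields $W$ are complete. Suppose $O\ne M$, and take a slab in $O$ with a boundary plaque in $\partial O$. The fields $W$ extend to this plaque, and are tangent to it by completeness. They span $\mathfrak h$.

Choose $W$ in a subalgebra $\mathfrak{sl}_2\subset\mathfrak h$, so that $\mathrm{Ad}(\exp\mathbb RW)$ is compact. This group permutes the algebras $\mathfrak a_p$ transitively. A limit of them at the boundary is thus a conjugate of one of them, and it lies in $\mathcal T$ along the boundary plaque. Since $\mathfrak h$ preserves the plaque, the ideal generated by this limit also lies in $\mathcal T$ there. That ideal is abelian, because its brackets are Killing fields vanishing on a hypersurface. But by (12) it maps onto $\mathfrak{sl}_2$. This contradiction shows that $O=M$. ∎

## 5. The case $K\equiv0$

Each leaf now has a unique positive solution $y$ up to scale. Its logarithmic gradient is bounded and has closed graph, so it is continuous on $M$. It equals $\xi$ almost everywhere. Hence $N$ is $C^1$, (6) holds everywhere, and $\xi\perp H$. Put
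$$z=(n_T,\ \xi\wedge n_T).$$

**Proposition 11.** *The line bundle $\mathbb Rz$ is $D$-parallel. In particular $F$ is smooth.*

*Proof.* **Step 1: on a dense open set.** Work in a good box with leaves $L_t$ and algebras $\mathfrak a_t$. Let $\mathfrak k\subset\mathfrak g$ consist of the fields tangent to all its leaves. By (12), the action of $\mathfrak a_t$ on the leaf space vanishes to third order at $t$. Shrink the box so that the fields of $\mathfrak g$ preserving $F$ act either trivially or transitively on its leaf space. Lie's theorem then gives $\mathfrak a_t\subset\mathfrak k$, so each $\mathfrak a_t$ is an abelian ideal of $\mathfrak k$.

Let $Y_t\in\mathfrak a_t$ be a smooth family. Write $Y_t=y\psi\,n_0$ on $L_t$, with $y=g(n_0,\partial_t)$ after fixing signs. Differentiating the tangency of $Y_t$ to $N$ shows that $X=dY_t/dt\in\mathfrak k$ satisfies
$$X\equiv y^2\nabla\psi\pmod N\quad\text{on }L_t .$$
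By (7) and $\xi\perp H$, the function $\mu=y^2|\nabla\psi|^2$ is constant and $Xy=0$. Hence
$$[X,Y_t]=\mu\,yn_0+cY_t\quad\text{on }L_t\tag{13}$$
for a constant $c$. Since $V\ne0$, we can arrange $\mu\ne0$. So $Z_t=yn_0$ belongs to $\mathfrak a_t$.

The flows of $\mathfrak k$ preserve positive solutions, so each $\mathbb RZ_t$ is an ideal. Its weight depends continuously on $t$ and has finitely many possible values, so it is constant. Thus $dZ_t/dt$ is also a weight vector, or zero. It lies in $\mathfrak a_t$, by the formula for $X$ with $\psi=1$. By (13), the only weight vectors in $\mathfrak a_t$ are the multiples of $Z_t$. So $\mathbb RZ_t$ is independent of $t$, and $\mathbb Rz$ is parallel on the box.

**Step 2: at an arbitrary point $x$.** The 1-jet of a null Killing field tangent to $N$ satisfies the quadratic equations
$$g(Y,Y)=0,\quad AY=0,\quad Y\wedge A=0,\quad g(AW,AW)+g(R(W,Y)W,Y)=0\ \text{ for all }W.\tag{14}$$
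By Step 1 and continuity, $z(p)\in\mathfrak g_p$ for every $p$. Likewise, the transport of $z(p)$ along the $T$-orbit satisfies (14) to infinite order at $p$.

Let $L$ be the leaf of $x$. Let $\mathcal C\subset\mathfrak g_x$ be the cone of vectors whose transports along $L$ all satisfy (14). It is real algebraic, so finitely many of these equations define it. Let $x_t$ be the $T$-orbit of $x$, and let $a_t$ be the transport of $z(x_t)$ to $x$. As in Lemma 6, $a_t$ satisfies each equation up to $O(t^\infty)$. By Łojasiewicz's inequality,
$$\mathrm{dist}(a_t,\mathcal C)=O(t^\infty).\tag{15}$$

We claim that *there is a single $\zeta\in T_xM$ such that every member of $\mathcal C$ has the form $(Y,\zeta\wedge Y)$ at $x$.*

Take a nonzero member of $\mathcal C$ and transport it over $\tilde L$. At a zero of $Y$, the image of $A$ would be totally null by (14), forcing $A=0$. So $Y$ is a nowhere zero null field, and $A=\zeta\wedge Y$ with $\zeta\perp Y$.

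The transport equation shows that $g(Y,n_0)$ is a solution. It has constant weak sign, so it is a multiple of $y$. If it vanishes, then $Y$ is a solution without zeros, hence a multiple of $Z=yn_0$.

Otherwise, normalize $g(Y,Z)=y^2$ and choose $\zeta\perp Y,Z$. Differentiating $g(Y,Z)$ along $TL\cap Y^\perp$ shows that $\zeta$ is the lift of $\xi$ orthogonal to $Y$. Then $Y^\flat/y^2$ is closed on $\tilde L$. For a second such field $Y_1$, we get $Y-Y_1\equiv y^2\nabla\psi \pmod N$ with $\psi$ basic. The Killing equation for $Y-Y_1$ along $L$ is exactly (7). So $\nabla\psi\in H$, which is orthogonal to $\xi$. Hence $\zeta\perp Y_1$ as well, proving the claim.

By (6) and the continuity of $\xi$, transport along $T$ preserves tangency to $N$ to first order. So the first component of $a_t$ lies in $N_x+o(t)$. By (15) and the claim, $a_t\in\mathbb Rz(x)+o(t)$. Thus $\mathbb Rz$ has zero derivative along $T$ at every point. It is also parallel along the leaves. ∎

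If the flat line bundle $\mathbb Rz$ has nontrivial holonomy, we obtain a nonzero homomorphism $\pi_1(M)\to\mathbb R\subset\widetilde{\mathrm{PSL}}_2(\mathbb R)$, and $(*)$ holds. Otherwise there is a global Killing field $Z$ spanning $N$, with $\nabla Z=\xi\wedge Z$.

**Proposition 12.** *If $Z$ is globally defined, $F$ is transversally projective.*

*Proof.* Choose finitely many compact geodesic segments $\gamma$, with $g(Z,\dot\gamma)=1$, whose interiors meet every leaf. Work first in the dense open saturated set where $\mathfrak a_t\subset\mathfrak k$, as in Step 1 above. Along $\gamma$, identify $S$ with $\{Z,\dot\gamma\}^\perp$. Let $e(t)$ be a smooth unit section of $V$, and let $Y_t\in\mathfrak a_t$ have 1-jet $(0,e\wedge Z)$ at $\gamma(t)$. Since $e\perp\xi$, its covariant derivative $\dot e$ lies in $S$.

**Step 1: the component of $\dot e$ orthogonal to $V$ is uniformly bounded.** The field $X=dY_t/dt$ has 1-jet $(e,\ \xi\wedge e+\dot e\wedge Z)$ at $p=\gamma(t)$. It is tangent to the leaf and commutes with $Z$.

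Take a horizontal unit vector $P\perp V$ at $p$, and extend it over the orbit of $p$ by the flows of $X$ and $Z$. On that orbit,
$$\nabla_XP=\langle\xi,P\rangle X+\theta Z,\qquad\nabla_ZP=\langle\xi,P\rangle Z,$$
where $\theta=\langle\dot e,P\rangle_p$ is a constant.

Put $\alpha=T/g(T,Z)$. The flows preserve $Z$, so their factors $\chi$ are bounded below. By Lemma 7, $g(\alpha,P)$ is bounded on the orbit.

Let $X^h$ be the horizontal unit field on the orbit that is congruent to $X$ modulo $Z$. We have $g(\nabla_{X^h}\alpha,Z)=-\langle\xi,X\rangle=0$. Therefore
$$\big|X^h\,g(\alpha,P)-\theta\big|=|g(\nabla_{X^h}\alpha,P)|\le\sup_M\|\nabla\alpha\| .$$
Integrating along a complete trajectory of $X^h$ gives $|\theta|\le\sup_M\|\nabla\alpha\|$.

**Step 2: a bounded projective connection.** For $s\ne t$ close, $[\mathfrak a_s,\mathfrak a_t]\subset\mathfrak a_s\cap\mathfrak a_t=\mathbb RZ$. So the bracket gives a pairing
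$$\omega(s,t):\mathfrak a_s/\mathbb RZ\times\mathfrak a_t/\mathbb RZ\to\mathbb R .$$
Put $k=\dim V$. The bidifferential $k^{-1}\partial_s\partial_t\log|\det\omega|\,ds\,dt$ is independent of bases and is invariant under the holonomy of $F$. (This is the usual construction for curves in a Lagrangian Grassmannian; see [AZ].)

Choose an orthonormal frame $e_i(t)$ of $V$, with fields $Y_{i,t}$ as above. The coefficient $g([Y_{i,s},Y_{j,t}],\dot\gamma)$ is the Wronskian of two Jacobi fields along $\gamma$. Up to a common sign, it equals
$$(t-s)\langle e_i(s),e_j(t)\rangle-\tfrac16(t-s)^3g(R(e_i,\dot\gamma)\dot\gamma,e_j)+O((t-s)^4),$$
where vectors are compared by parallel transport. Hence the bidifferential has coefficient $(t-s)^{-2}+q(s)/6+O(t-s)$, with
$$q=\frac2k\sum_i\Big(g(R(e_i,\dot\gamma)\dot\gamma,e_i)+3\,|\dot e_i^{\,\perp V}|^2\Big).$$
By Step 1, $q$ is uniformly bounded. Holonomy invariance says that
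$$q=(q\circ h)\,h'^2+\mathrm{Sch}(h)$$
on a dense open set, for every holonomy map $h$, where $\mathrm{Sch}$ is the Schwarzian derivative.

Extend $q$ to all points by taking its upper limit. Since $h$ is smooth, the identity then holds everywhere. The equation $\ddot\phi+\frac12q\phi=0$ has a bounded Borel coefficient, so its solution space is two-dimensional. Ratios of independent solutions give transverse $C^2$ charts in which every holonomy map is projective. ∎

## 6. Proof of the theorems

If there are two distinct limit foliations, Proposition 5 gives $(*)$ and Theorem B. If there is only one, they follow from Proposition 10 when $K\not\equiv0$, and from Propositions 11 and 12 when $K\equiv0$.

Finally, property (T) passes to finite-index subgroups, and a group with (T) acting on the hyperbolic plane fixes a point. Its image in $\widetilde{\mathrm{PSL}}_2(\mathbb R)$ therefore lies in a copy of $\mathbb R$, and so is trivial. Finite groups have (T). This proves Theorem A. ∎
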